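# Absolute purity for motivic cohomology and algebraic cobordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that motivic cohomology and algebraic cobordism satisfy absolute purity, with integral coefficients, on all regular schemes. We deduce Déglise's conjecture for the motivic sphere, apart from its $\eta$-periodic part in residue characteristic $2$. We also obtain an integral intersection product on the Chow groups of every regular scheme. The proof uses Milnor excision to follow a hypothetical obstruction class through nested non-archimedean discs.

## 1. Introduction

Regular schemes are assumed noetherian and of finite dimension. Let $i\colon Z\to X$ be a closed immersion of regular schemes with normal bundle $\mathcal N$, and let $M\in\mathbf{SH}(\operatorname{Spec}\mathbb Z)$. There is a purity transformation [DJK, §4.3]
$$i^*M_X\otimes \mathrm{Th}(-\mathcal N)\longrightarrow i^!M_X .$$
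We call $M$ *pure along $i$* if this map is invertible, and *absolutely pure* if this holds for all $i$.

Déglise conjectured that the sphere $\mathbf 1$ is absolutely pure [Dég, Conjecture B]. This would imply the same for all cellular spectra, notably algebraic cobordism $\mathrm{MGL}$ and motivic cohomology $H\mathbb Z$. Here $H\mathbb Z$ is Spitzweck's spectrum, equivalently the zeroth slice of the sphere [BEM]. The conjecture is the motivic form of Grothendieck's purity conjecture, proved by Gabber [Fuj].

**Previous results.**

* Purity holds for all $M$ when $X$ lies over a field [DFJK, Appendix C].
* Absolute purity holds for $\mathrm{KGL}$ and $H\mathbb Q$ [CD, 13.6.3, 14.4.1], for $\mathbf 1_{\mathbb Q}$ [DFJK], and for hermitian K-theory [CHN].
* Jin recently proved that the sphere is pure along $i$ after inverting every prime that is not invertible on $X$ [Jin, Theorem 1.4].
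* Without inverting these primes, purity along closed points of Dedekind schemes is known for $H\mathbb Z$ [FS], for $\mathrm{MGL}$ ([Jin], using [BH]), and for $\mathbf 1[\eta^{-1}]$ [Rön].

These results leave open the $p$-primary case for general ramified regular local rings of mixed characteristic $(0,p)$. Alterations do not reach it, because their degrees may be divisible by $p$.

**New results.**

**Theorem A.** *The spectrum $H\mathbb Z$ is absolutely pure. In particular, if $Z\subset X$ are regular and $Z$ has codimension $c$, then*
$$H^{n-2c}(Z,\mathbb Z(j-c))\xrightarrow{\ \sim\ }H^n_Z(X,\mathbb Z(j))\qquad\text{for all } n,j.$$

**Theorem B.** *The spectra $\mathrm{MGL}$, $\mathbf 1/\eta$ and $\mathbf 1[1/2]$ are absolutely pure. The integral sphere $\mathbf 1$ is pure along $Z\to X$ whenever $Z$ has no point of characteristic $2$.*

**Corollary C.** *For every regular scheme $X$ we have $\mathrm{CH}^j(X)\cong H^{2j}(X,\mathbb Z(j))$. Hence $\mathrm{CH}^*(X)$ is a commutative ring, contravariant for all morphisms of regular schemes. Products of properly intersecting cycles are given by Serre's Tor formula.*

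Gillet and Soulé constructed such a product after tensoring with $\mathbb Q$ [GS].

One case of Déglise's conjecture is not settled here: that of $\mathbf 1[\eta^{-1}]$ in mixed characteristic $(0,2)$. Among recent preprints, Theorem A and Corollary C rely on [BEM]. Theorem B also relies on [BH], and its last sentence on [Jin].

**Method.** Elmanto, Hoyois, Iwasa and Kelly showed that motivic spectra over a valuation ring can be cut along a prime ideal, and deduced Milnor excision [EHIK]. Their idea lets one treat valuations one rank at a time. We use it to discard the higher-rank points of a non-archimedean disc.

We first turn purity into a vanishing statement for rings that agree with a characteristic $p$ polydisc modulo a pseudo-uniformizer. Such a ring need not map to a polydisc, but subdiscs can be lifted to it. By induction on the dimension, an obstruction class has finite support. One Milnor square shows that the class survives on a smaller disc. A second shows that it survives on the intersection of a nested sequence of discs. A third reduces dimension zero to valuation rings of rank one, where we compute directly.

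Expressing purity as a vanishing statement over an infinitely ramified base follows [AE]. Comparison with characteristic $p$ is in the spirit of [ČS]. Section 4 is a self-contained version of the key polynomials of MacLane and Vaquié [Mac, Vaq].

## 2. Preliminaries

Fix primes $p$ and $\ell$, possibly equal. For a qcqs scheme $X$ put
$$E(X)=\bigoplus_j \operatorname{map}\big(\mathbf 1_X,H\mathbb Z/\ell\,(j)\big),\qquad H(X)=\pi_*E(X).$$
We write $E(R)$ for $E(\operatorname{Spec}R)$. For closed $Z\subset X$ with quasi-compact complement, let $E_Z(X)$ be the fibre of $E(X)\to E(X\setminus Z)$. Its homotopy $H_Z(X)$ is an $H(Z)$-module, compatibly with pullback. We use the following facts.

**(E1)** $E$ is an $\mathbb A^1$-invariant cdh sheaf. It commutes with filtered colimits of rings and satisfies the projective bundle formula [BEM, Theorems 1.1, 1.6]. In particular it is insensitive to nil ideals.

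**(E2) Milnor excision** [EHIK, Corollary 1.2]. If $R\to R'$ maps an ideal $J$ bijectively onto an ideal of $R'$, then
$$E(R)\simeq E(R')\times_{E(R'/J)}E(R/J).$$

**(E3)** A section $\sigma$ of a vector bundle has an Euler class $e(\sigma)\in H_{V(\sigma)}(X)$, the pullback of the Thom class. For a function $f$, the class $e(f)$ is, up to a universal sign, the boundary of the symbol $\{f\}\in H^1(X[1/f],\mathbb Z/\ell(1))$. Thus $e(f)=0$ if $f$ is an $\ell$-th power.

**Lemma 2.1.** *Let $Z=V(x_1,\dots,x_d)\subset X$ with $d\ge1$. Let $X'\subset\mathbb P^{d-1}_X$ be the locus where $(x_1,\dots,x_d)$ lies in $\mathcal O(-1)\subset\mathcal O^d$. Let $\sigma$ be the resulting section of $\mathcal O(-1)$, with zero locus $D=\mathbb P^{d-1}_Z$, and put $h=c_1(\mathcal O(1))$. Then*
$$0\to H_Z(X)\to H_D(X')\to H(D)/H(Z)\to0$$
*is exact. The first map sends $e(x_1)\cdots e(x_d)$ to $h^{d-1}e(\sigma)$. The second sends $a\,e(\sigma)$ to $-ah$ for $a\in H(D)$.*

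*Proof.* By cdh descent, $E_Z(X)\to E_D(X')$ and $E(Z)\to E(D)$ have the same cofibre. Its homotopy is $H(D)/H(Z)$. Since $e(\sigma)$ restricts to $-h$ on $D$, the projective bundle formula shows that the second map is surjective. So the long exact sequence breaks up. The formula for the first map is multiplicativity of Thom classes, since $\mathcal O^d/\mathcal O(-1)$ has top Chern class $h^{d-1}$. ∎

Let $\Lambda=\mathbb Z[s^\gamma:\gamma\in\mathbb R_{\ge0}]$ be the monoid ring, and let $I=(s^\gamma:\gamma>0)$. For a $\Lambda$-algebra $S$ put
$$\bar S=S/IS,\qquad F(S)=\operatorname{fib}\big(E(S)\to E(S[1/s])\big).$$
A *$\Lambda$-valuation ring* is the ring of a real-valued valuation $v$ of residue characteristic $p$, equipped with a $\Lambda$-algebra structure such that $v(s^\gamma)=\gamma$.

## 3. Valuation rings

A $p$-quasisyntomic ring $V$ is *$F$-smooth* [BM, Definition 1.7] if the following hold for every $i$, where $\Delta$ denotes prismatic cohomology.

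1. The fibre of $\varphi_i\colon\mathcal N^i\Delta_V\to\overline\Delta_V\{i\}$ has $p$-complete Tor-amplitude in degrees $\ge i+2$.
2. The Nygaard filtration on $\Delta_V\{i\}$ is complete.

We use two facts about valuation rings.

* An extension of valuation rings of characteristic zero has discrete cotangent complex [GR, 6.5.8]. This complex has Tor-amplitude in $[-1,0]$, as does every module over a valuation ring.
* A valuation ring $W$ of characteristic $p$ is Cartier smooth ([GR, 6.5.8, 6.5.21] and Gabber's theorem in [KST, Appendix]). That is, $L_{W/\mathbb F_p}$ is a flat module and the derived de Rham complex $\mathrm{dR}_{W/\mathbb F_p}$ equals $\Omega^\bullet_{W/\mathbb F_p}$.

**Lemma 3.1.** *Let $V$ be a valuation ring of mixed characteristic $(0,p)$. Suppose $p=u\varpi$, where $u$ is a unit and $\varpi$ has a compatible system of $p$-power roots. Then $V$ is $F$-smooth.*

Over a perfectoid valuation ring this is due to Bouis [Bou], whose lifting argument we use in Step 2.

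*Proof.* The first fact above shows that $V$ is $p$-quasisyntomic. Let
$$P=\mathbb Z_p[\varpi^{1/p^\infty}]^\wedge_p/(\varpi),$$
where $\varpi$ is now a variable and $\varphi(\varpi^a)=\varpi^{pa}$. Then $(P,(p))$ is a prism. A subscript $1$ will denote reduction modulo $p$. The ring $V_1=V/\varpi$ is flat over $P_1$.

*Step 1: $L_{V_1/P_1}$ is a flat module.* Let $V^a$ be an extension of $V$ to an algebraic closure of its fraction field. Its tilt is perfect and $\varpi^\flat$-torsion-free, and reduces to $V^a_1$ modulo $\varpi^\flat$. Hence $L_{V_1^a/P_1}=0$, and
$$L_{V_1/P_1}\otimes V^a_1\simeq (L_{V^a/V}\otimes^L V_1^a)[-1].$$
This complex is connective and has Tor-amplitude in $[0,1]$, so it is a flat module. Flatness descends along $V_1\to V_1^a$.

*Step 2: $\mathrm{dR}_{V_1/P_1}$ is Hodge complete.* By Step 1, we must show that it equals $\Omega^\bullet_{V_1/P_1}$. This assertion is stable under filtered colimits, so we may assume $V$ countable.

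Then $L_{V_1/P_1}$ is flat and countably presented, so it has projective dimension at most $1$. Hence the obstruction group $\operatorname{Ext}^2(L_{V_1/P_1},V_1)$ vanishes. Lifting successively, we obtain a $\varpi$-complete, $\varpi$-torsion-free $\mathbb F_p[\varpi^{1/p^\infty}]$-algebra $W$ with $W/\varpi=V_1$.

Every nonzero element of $W$ has the form $\varpi^{n/p}y$ with $y\notin\varpi^{1/p}W$. Such a $y$ divides $\varpi^{1/p}$ modulo $\varpi$, hence also in $W$ by completeness. Any two such $y$ are comparable under divisibility, since they are so modulo $\varpi$ and both divide $\varpi$. Thus $W$ is a valuation ring of characteristic $p$. Reducing $\mathrm{dR}_W\simeq\Omega_W^\bullet$ modulo $\varpi$ proves the claim.

*Step 3: comparison.* Choose a quasisyntomic cover of $V^\wedge_p$ by a quasiregular semiperfectoid ring, and let $Q$ be a term of its completed Čech nerve. Let $A=A_{\inf}(Q)$, choose $\tilde u\in A$ lifting $u$, and put $d=p-\tilde u[\varpi^\flat]$. Then $(A,(d))$ is a perfect prism and $\Delta_Q=\Delta_{Q/A}$.

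The element $\varpi$ is a nonzerodivisor in $Q$, so $\varpi^\flat$ is one in $Q^\flat$. We therefore have maps of bounded prisms
$$(A,(d))\longrightarrow (A/[\varpi^\flat],(p))\longleftarrow(P,(p)).$$
Prismatic cohomology and its Nygaard filtration commute with base change along the first map. The second has zero cotangent complex modulo $p$, so it does not change them, by the Hodge–Tate and de Rham comparisons. (See [BS, §§7, 12, 15] and [BL, §§5.1–5.2].) We obtain
$$\Delta_Q/[\varpi^\flat]\cong\Delta_{Q_1/P},\qquad
\mathcal N^{\ge i}\Delta_Q/[\varpi^\flat]^{1/p}\cong\mathcal N^{\ge i}\varphi^*\Delta_{Q_1/P}.$$
Under these isomorphisms the prismatic ideal $\mathcal I$ becomes $(p)$, and Frobenius becomes relative Frobenius. All these objects are discrete, and the isomorphisms are induced by the unique map of prisms $\Delta_Q\to\Delta_{Q_1/P}$ under $Q$. So they are functorial in $Q$, and we may totalize.

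By quasisyntomic descent, the reduction modulo $p$ of $\mathcal N^i\Delta_V\to\overline\Delta_V\{i\}$ is the map
$$\mathrm{Fil}_i^{\rm conj}\overline\Delta_{V_1/P}\to\overline\Delta_{V_1/P}.$$
Its cofibre has an exhaustive filtration with graded pieces $\Omega^n_{V_1/P_1}[-n]$ for $n>i$. Step 1 now gives (1).

For (2), filter the cofibre of the Nygaard completion map of $\Delta_V\{i\}$ by powers of $\mathcal I$. This filtration is complete, and its graded pieces are derived $p$-complete $V$-complexes. It suffices to show that they vanish modulo $\varpi^{1/p}$. There the twists are trivialized by the generator $p$ of $\mathcal I$. Use the cofibre sequences [BL, §5.2]
$$\mathcal N^{\ge n-1}\varphi^*\Delta_{Q_1/P}\xrightarrow{p}\mathcal N^{\ge n}\varphi^*\Delta_{Q_1/P}\to\mathrm{Fil}^n_{\rm Hodge}\mathrm{dR}_{Q_1/P_1}.$$
They identify each reduced graded piece with the cofibre of the Hodge completion map of $\mathrm{dR}_{V_1/P_1}$. This is zero by Step 2. ∎

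**Proposition 3.2.** *If $V$ is a $\Lambda$-valuation ring, then $F(V)=0$.*

*Proof.* By Nisnevich excision we may assume $V$ henselian. Let $K=V[1/s]$. Both $V$ and $K$ are points of the cdh topology, and $K^\times=V^\times\cdot(K^\times)^\ell$. We compare $E(V)$ and $E(K)$ in weight $j\ge0$; both vanish in negative weights.

*Case $\ell\ne p$.* The two sides are given by $\tau^{\le j}R\Gamma_{\text{ét}}(-,\mu_\ell^{\otimes j})$ [BEM, Theorem 1.1(4)]. The value group is divisible, so the inertia group is pro-$p$, and the two sides agree.

*Case $\ell=p=\operatorname{char}K$.* We must show that $\Omega^j_{V,\log}\to\Omega^j_{K,\log}$ is bijective [BEM, Theorem 1.1(5)]. It is injective because $\Omega^j_V$ is flat. The target is generated by symbols (Bloch–Gabber–Kato), hence by symbols of units.

*Case $\ell=p$, $\operatorname{char}K=0$.* Here $p=us^\gamma$ with $u$ a unit. By Lemma 3.1, every valuation ring of mixed characteristic $(0,p)$ that receives a map from $V$ is $F$-smooth. This implies the hypothesis $\mathrm{Val}(\operatorname{Spec}V,p,n)$ of [BEM, §1.3] for all $n$. Under that hypothesis, mod $p$ motivic cohomology in weight $j$ is the cdh sheafification of $\tau^{\le j}\mathbb F_p(j)^{\rm syn}$ [BEM, Theorems 1.1(9), 1.10 and §1.3]. Its value on $V$ is therefore $\tau^{\le j}\mathbb F_p(j)^{\rm syn}(V)$.

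Let $\iota\colon\operatorname{Spec}K\to\operatorname{Spec}V$. Since $V$ is $F$-smooth, [BM, Theorem 1.8] applies to the map of étale complexes
$$\mathbb F_p(j)^{\rm syn}\to\tau^{\le j}R\iota_*\mu_p^{\otimes j}.$$
It is an isomorphism in degrees below $j$. In degree $j$ it is injective, with image generated by symbols of units. By the norm residue theorem, $H^j(K^{\rm sh},\mu_p^{\otimes j})$ is generated by symbols, hence by symbols of units. So the map is an equivalence. Apply $\tau^{\le j}R\Gamma$. ∎

## 4. Discs

Let $\mathcal O_K$ be a $\Lambda$-valuation ring of characteristic $p$, with fraction field $K$ and residue field $k$. A *disc* over $K$ is a ring
$$B=\{g\in K[y]:\mu(g)\ge0\},$$
where $\mu$ is a real-valued valuation of $K(y)$ extending $v$, such that $\bar B$ is a polynomial ring $\kappa[T]$ over a field $\kappa$ algebraic over $k$. An example is $\mathcal O_K[y]$.

For $0\ne g\in K[y]$, let $\tilde g\in\bar B\setminus\{0\}$ be the class of $s^{-\mu(g)}g$. Call $g$ *constant on $B$* if $\tilde g\in\kappa$.

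Let $\deg B$ be the least degree of a polynomial that is nonconstant on $B$. Put $r(B)=\mu(\psi)$, where $\psi$ is monic of that degree and nonconstant on $B$. This is independent of $\psi$. Indeed, for a different choice $\psi'$, the difference $\psi'-\psi$ is constant on $B$. So $\mu(\psi')=\min(\mu(\psi),\mu(\psi'-\psi))\le\mu(\psi)$, and symmetrically.

An inclusion of discs $B\subset B'$ is *strict* if $\bar B$ maps into the field $\kappa'\subset\bar B'$. A polynomial that is constant on $B$ is constant on $B'$, with the same valuation. If the inclusion is strict and $g$ is nonconstant on $B'$, then $\mu'(g)>\mu(g)$. Hence, for strict inclusions,
$$\deg B\le\deg B',\qquad\text{and}\qquad r(B)<r(B')\ \text{ if the degrees are equal.}\tag{4.1}$$

**Lemma 4.1.** *Let $P\in\kappa[T]$ be irreducible. Let $\phi$ have least degree among the nonzero polynomials with $P\mid\tilde\phi$, and normalize it so that $\mu(\phi)=0$. Then $(\tilde\phi)=(P)$. For $\gamma>0$, the ring $B'=B[\phi/s^\gamma]$ is a disc, and $\bar B'$ is the polynomial ring over $\kappa[T]/P$ on the class of $\phi/s^\gamma$. In particular $B\subset B'$ is strict.*

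*Proof.* Write $g=q\phi+\rho$ with $\deg\rho<\deg\phi$. If $\mu(\rho)<\mu(g)$, then $\tilde\rho=-\tilde q\tilde\phi$, contradicting minimality. So $\mu(g)=\min(\mu(q),\mu(\rho))$.

Take for $g$ a lift of $P$. The class of $\rho$ in $\bar B$ is divisible by $P$, so it is zero by minimality. Thus $\tilde\phi\mid P$.

Iterating the division gives $\mu(\sum g_i\phi^i)=\min\mu(g_i)$ whenever $\deg g_i<\deg\phi$. So $B'=\{\mu'\ge0\}$, where
$$\mu'\Big(\sum g_i\phi^i\Big)=\min_i\big(\mu(g_i)+i\gamma\big).$$
The sequence $s^\gamma,\phi$ is regular, so $B'=B[T']/(s^\gamma T'-\phi)$ and $\bar B'=(\kappa[T]/P)[T']$. This ring is a domain, so $\mu'$ is a valuation. ∎

For an $s$-torsion-free $\Lambda$-algebra $S$ put
$$S_*=\{x\in S[1/s]:Ix\subset S\}.$$
Since $I=I^2$, this is a ring, and $IS_*=IS$.

**Lemma 4.2.** *Let $B_1\subset B_2\subset\cdots$ be strict inclusions of discs, with union $B_\infty$. Then $\bar B_\infty$ is the field $\kappa_\infty=\bigcup\kappa_n$, and one of the following holds.*

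*(a) There is a $\Lambda$-algebra map from $B_\infty$ to a $\Lambda$-valuation ring $\mathcal O_{K'}$ that is bijective modulo $s^\lambda$ for every $\lambda>0$.*

*(b) The ring $B^+=(B_\infty)_*$ is a disc, and $\bar B^+=\kappa_\infty[T]$.*

*Proof.* The first assertion follows from strictness. Put $\mu_\infty=\sup\mu_n$. Call $g$ *stable* if it is constant on some $B_n$. In that case $\mu_n(g)$ is eventually constant.

Suppose that every $g$ is stable or lies in the prime ideal $\mathfrak q=\{\mu_\infty=\infty\}$. Let $K'=\operatorname{Frac}(K[y]/\mathfrak q)$, valued by $\mu_\infty$. If $\mu_\infty(g)\ge\lambda$, then $\mu_n(g)\ge\lambda$ for large $n$. This gives injectivity in (a). Every element of $\mathcal O_{K'}$ is a fraction $g/g'$ with $g,g'\in B_\infty$ and $\mu_\infty(g')=0$. Such a $g'$ is a unit modulo $I$, hence modulo $s^\lambda$. This gives surjectivity.

Otherwise choose a nonzero unstable $\phi$ of least degree $N$. The sequence $\mu_n(\phi)$ increases strictly; let $\gamma$ be its supremum. Write $g=\sum g_i\phi^i$ with $\deg g_i<N$. For large $n$, the nonzero $g_i$ are constant on $B_n$, while $\tilde\phi$ is transcendental over $\kappa_n$. Therefore
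$$\mu_n(g)=\min_i\big(\mu_\infty(g_i)+i\mu_n(\phi)\big)\qquad(n\gg0).\tag{4.2}$$
If $\gamma=\infty$, then $g$ is stable when $g_0\neq0$ and lies in $\mathfrak q$ when $g_0=0$. That is the previous case. So $\gamma<\infty$, and $\mu_\infty$ is a valuation with $B^+=\{\mu_\infty\ge0\}$.

Put $t=s^{-\gamma}\phi$. By (4.2), $\mu_\infty(\sum g_it^i)=\min\mu_\infty(g_i)$ when $\deg g_i<N$. If $\sum g_it^i\in B_\infty$, then (4.2) and $\mu_n(t)<0$ force $\mu_\infty(g_i)>0$ for $i\ge1$. So $\kappa_\infty\subset\bar B^+$ consists exactly of the classes of elements of degree $<N$. It follows that the powers of $t$ form a $\kappa_\infty$-basis of $\bar B^+$. ∎

**Lemma 4.3.** *Let $S$ and $A$ be $s$-torsion-free $\Lambda$-algebras, and let $0<\lambda'<\lambda$. A $\Lambda$-algebra isomorphism $\theta\colon S/s^\lambda\cong A/s^\lambda$ induces a compatible isomorphism $S_*/s^{\lambda'}\cong A_*/s^{\lambda'}$.*

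*Proof.* For $x\in S_*$ and $0<\epsilon\le\lambda-\lambda'$, let $a_\epsilon\in A$ represent $\theta(s^\epsilon x)$. For $\epsilon'<\epsilon$ we have
$$s^{-\epsilon}a_\epsilon-s^{-\epsilon'}a_{\epsilon'}\in s^{\lambda-\epsilon}A\subset s^{\lambda'}A.$$
So $s^{-\epsilon}a_\epsilon$ lies in $A_*$ and is well defined modulo $s^{\lambda'}$. The resulting map is $\Lambda$-linear. It is multiplicative, as one sees by using $\epsilon/2$ for each factor. The same construction for $\theta^{-1}$ gives its inverse. ∎

## 5. The vanishing theorem

A *model of dimension $m$* is a ring $\mathcal O_K[z_1,\dots,z_m]$ or $B[z_1,\dots,z_{m-1}]$, for any $K$ and $B$ as in §4. A *lift* of a model $A$ is an $s$-torsion-free $\Lambda$-algebra $S$ with a $\Lambda$-algebra isomorphism $\theta\colon S/s^\lambda\cong A/s^\lambda$. We call $\lambda>0$ its *precision*. The ring $S$ may have mixed characteristic.

**Theorem 5.1.** *If $S$ is a lift of a model, then $F$ vanishes on every localization of $S$.*

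The proof is by induction on the dimension $m$, for all $K$ simultaneously.

### Dimension zero

Here $V(s)$ is a single point, so we may replace $S$ by its local ring at $IS$. Put $\mathfrak p=\bigcap_n s^nS$.

An element outside $\mathfrak p$ can be written as $s^{n\lambda}x$ with $x\notin s^\lambda S$. Then $\theta(x)$ is $s^\gamma$ times a unit for some $\gamma<\lambda$, and so the same is true of $x$. Hence $V=S/\mathfrak p$ is a $\Lambda$-valuation ring.

Multiplication by $s$ is bijective on $\mathfrak p$, so $\mathfrak p$ is also an ideal of $S[1/s]$. By (E2), $F(S)\simeq F(V)$. This vanishes by Proposition 3.2.

### The inductive step

Let $m\ge1$. Since $\mathcal O_K[y]$ is a disc, we need only treat models $A=B[z]$, where $z=(z_1,\dots,z_{m-1})$. For a lift $S$, cohomology with supports in $V(s)$ defines a Zariski sheaf, also written $F$, on
$$Y=\operatorname{Spec}\bar S=\operatorname{Spec}\kappa[T,z].$$

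**Step 1. For every such lift $S$ and every open $U\subset Y$,**
$$F(U)\simeq\bigoplus_{x\in U\text{ closed}}E_x(\operatorname{Spec}S).\tag{5.1}$$

Let $\xi\in Y$ be a non-closed point. One of the coordinates is transcendental over $\kappa$ at $\xi$.

* If it is $T$, localize $A$ at $B\setminus IB$. The result is $\mathcal O_{K(y)}[z]$, where $K(y)$ is valued by $\mu$.
* If it is $z_i$, localize $A$ at the elements of $\mathcal O_K[z_i]$ with nonzero reduction. This turns $B[z_i]$ into a disc over $K(z_i)$, for the Gauss extensions of $v$ and $\mu$. Its reduction is $\kappa(z_i)[T]$.

In both cases we get a model of dimension $m-1$. The corresponding localization of $S$ lifts it, and $S_\xi$ is a further localization. By induction, $F$ vanishes on all localizations of $S_\xi$. So only closed points contribute to the coniveau filtration of $F(U)$, which proves (5.1).

In particular, restriction to an open subset is split surjective. It remains to prove that $F(S)=0$.

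Define a *state* to be a disc $B$, a lift $S$ of $B[z]$, and a **nonzero** class $\alpha\in\pi_*F(S)$. We must show that no state exists. A *refinement* of a state is a state $(B',S',\alpha')$ of precision $\lambda'\le\lambda$ such that $B\subset B'$ is strict, together with a $\Lambda$-algebra map $S\to S'$. This map must send $\alpha$ to $\alpha'$ and agree with $B[z]\to B'[z]$ modulo $s^{\lambda'}$.

Take $\phi$ as in Lemma 4.1, and choose $f\in S$ with $\theta(f)=\phi$. Then $f$ is a nonzerodivisor modulo $s^\gamma$ for $\gamma\le\lambda$, hence for all $\gamma>0$ by dévissage. So
$$S_\gamma:=S[f/s^\gamma]=S[T']/(s^\gamma T'-f).$$
This presentation shows that $S_\gamma$ lifts $B[\phi/s^\gamma][z]$ with the *same* precision $\lambda$. If $\alpha$ remains nonzero in $F(S_\gamma)$, we call the result an *elementary refinement*.

**Step 2. Every state has an elementary refinement.**

Put $X=\operatorname{Spec}S$. By (5.1), we can choose an irreducible $P\in\kappa[T]$ such that the part of $\alpha$ supported on $Z=V(P)\subset Y$ is nonzero. Choose $\phi$ and $f$ for this $P$. The locus $V(s)\subset\operatorname{Spec}S_\gamma$ maps into $Z$, so the rest of $\alpha$ dies in every $F(S_\gamma)$. It therefore suffices to prove:

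*If $\alpha\in H_Z(X)$ dies in $F(S_\gamma)$ for all $\gamma>0$, then $\alpha=0$.*

The regular divisor $Z\subset Y$ is cut out by $f$. By purity over a field,
$$\alpha|_Y=a\,e(f)\in H_Z(Y)\qquad\text{for some }a\in H(Z).$$
Apply Lemma 2.1 to the pair $(s^\gamma,f)$, whose zero scheme equals $Z$ up to a nil ideal. The resulting scheme $X'_\gamma$ has two affine charts, with rings
$$S_\gamma\qquad\text{and}\qquad C_\gamma=S[w_\gamma]/(fw_\gamma-s^\gamma).$$
On these charts $\sigma$ is given by $s^\gamma$ and by $f$, respectively. Consider
$$\beta_\gamma=\alpha-a\,e(\sigma)\in H_D(X'_\gamma).$$
It vanishes on the first chart, by the hypothesis and because $s^\gamma$ is an $\ell$-th power.

We claim that it also vanishes on the second chart when $\gamma$ is small. Let $C=\operatorname{colim}_{\gamma\to0}C_\gamma$, with transition maps $w_\gamma\mapsto s^{\gamma-\gamma'}w_{\gamma'}$. Let $J\subset C$ be the ideal generated by all the $w_\gamma$, so that $C/J=\bar S$.

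The sequence $s^\gamma,\ fw_\gamma-s^\gamma$ is regular in $S[w_\gamma]$. So $C_\gamma$ is $s$-torsion-free, and hence $f$-torsion-free. Also $w_\gamma=fw_{\gamma/2}^2$ in $C$. Thus $f$ acts bijectively on $J$, and (E2) applies to $C\to C[1/f]$. It gives
$$E_{V(f)}(\operatorname{Spec}C)\simeq E_Z(Y).$$
The class $\alpha-a\,e(f)$ is zero on the right. By (E1) it is zero on some $C_\gamma$, proving the claim.

Fix this $\gamma$. By Step 1 applied to $S_\gamma$, restriction from the first chart to the intersection of the two charts is surjective on $H_D$. Mayer–Vietoris now gives $\beta_\gamma=0$, that is, $\alpha=a\,e(\sigma)$ in $H_D(X'_\gamma)$.

By Lemma 2.1, $ah=0$ in $H(\mathbb P^1_Z)/H(Z)$, so $a=0$. The injectivity in Lemma 2.1 then gives $\alpha=0$.

**Step 3. Consider an infinite sequence of successive refinements, all of precision at least $\lambda>0$. For every $0<\lambda'<\lambda$, they have a common refinement of precision $\lambda'$.**

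Let $S_\infty$ be the colimit. Then $S_\infty/s^\lambda\cong B_\infty[z]/s^\lambda$, and $\alpha$ is nonzero in $F(S_\infty)$ by (E1).

In case (a) of Lemma 4.2, $S_\infty$ would lift the model $\mathcal O_{K'}[z]$ of dimension $m-1$. This contradicts the inductive hypothesis, so case (b) holds.

By Lemma 4.3, $S^+=(S_\infty)_*$ lifts $B^+[z]$ with precision $\lambda'$. The rings $S_\infty$ and $S^+$ share the ideal $IS_\infty$. The map between the quotients is
$$\kappa_\infty[z]\to\kappa_\infty[T,z].$$
By (E2) and $\mathbb A^1$-invariance, $E(S_\infty)\simeq E(S^+)$. The two rings agree after inverting $s$, so $F(S_\infty)\simeq F(S^+)$. Thus $\alpha$ is nonzero in $F(S^+)$.

**Step 4. Let $0<\lambda'<\lambda$. Every state of precision $\lambda$ has a refinement of precision $\lambda'$ whose disc has larger degree.**

Suppose not. Then all refinements of precision at least $\lambda'$ have the same degree $N$.

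Starting from the given state, construct states $(B_n,S_n,\alpha_n)$ as follows. Write $r_n=r(B_n)$. Let $g_n\in(0,\infty]$ be the supremum of the increases in $r$ over all elementary refinements of the $n$-th state; these exist by Step 2. Choose the next state to be an elementary refinement with
$$r_{n+1}-r_n\ge\min(1,g_n/2).\tag{5.2}$$
Step 3 gives a common refinement of precision $\lambda'$, with disc $B^+$. Step 2 gives a further refinement $(B',S',\alpha')$ of the same precision. By (4.1),
$$r_n<r(B^+)<r(B').$$
Put $\delta=\min\big(\lambda',\,r(B')-r(B^+)\big)>0$.

Let $\psi$ be monic of degree $N$ and nonconstant on $B'$. It is then nonconstant on $B_n$. So $\phi=s^{-r_n}\psi$ satisfies the hypothesis of Lemma 4.1 for $B_n$, with $P$ any irreducible factor of $\tilde\phi$.

Let $f\in S_n$ lift $\phi$. Since $\phi\in s^\delta B'$ and $\delta\le\lambda'$, the image of $f$ lies in $s^\delta S'$. Hence $S_n\to S'$ factors through $S_n[f/s^\delta]$, and $\alpha_n$ is nonzero there. This is an elementary refinement that increases $r$ by $\delta$.

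So $g_n\ge\delta$ for all $n$. By (5.2), $r_n\to\infty$, contradicting $r_n<r(B^+)$.

**Conclusion.** Suppose a state of precision $\lambda$ exists. Step 4 gives a sequence of refinements with precisions greater than $\lambda/2$ and with unbounded degrees. By Step 3 they have a common refinement. By (4.1) its degree bounds all their degrees, a contradiction. This proves Theorem 5.1. ∎

## 6. Proof of Theorem A

**Proposition 6.1.** *Let $R_0$ be noetherian and $t\in R_0$ a nonzerodivisor. Suppose $R_0/t\cong\kappa[y_1,\dots,y_r]$, with $\kappa$ a field of characteristic $p$. Then for every localization $R$ of $R_0$, multiplication by $e(t)$ is an isomorphism*
$$H(R/t)\to H_{V(t)}(\operatorname{Spec}R).$$

*Proof.* Put $X=\operatorname{Spec}R$. For a qcqs $X$-scheme $Y$, let $i\colon Y_0=V(t)\to Y$, with open complement $j\colon Y[1/t]\to Y$. Let $N(Y)$ be the spectrum of sections of $i^*j_*H\mathbb Z/\ell$, summed over all weights. By localization, it is the pushout of spectra
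$$E(Y_0)\leftarrow E(Y)\to E(Y[1/t]),$$
and there is an $E(Y_0)$-linear cofibre sequence
$$E_{Y_0}(Y)\to E(Y_0)\to N(Y).\tag{6.1}$$
By (E1), $N$ is an $\mathbb A^1$-invariant Zariski sheaf that commutes with filtered colimits of rings. It inverts proper, finitely presented maps that are isomorphisms after inverting $t$.

By (6.1), it suffices to show that $\pi_*N(X)$ is free over $H(R/t)$ on the classes $1$ and $\{t\}$.

*Step 1: for $X_n=\operatorname{Spec}R[x,u^{\pm1}]/(t-ux^n)$, the map $\pi_*N(X)\to\pi_*N(X_n)$ is injective.* Consider the subrings
$$A=R[x,\ x^n/t],\qquad A'=R[t/x,\ t/x^2,\dots,t/x^n]$$
of $R[1/t][x^{\pm1}]$. With $u=t/x^n$, we have $A[u]=A'[u^{-1}]=\mathcal O(X_n)$. Glue their spectra along $X_n$ to obtain a scheme $Y$.

The ring $A$ is finite over $R[u^{-1}]$, and $A'$ is finite over $R[u]$. So $Y$ is proper over $X$. Moreover $Y[1/t]=\mathbb P^1_{X[1/t]}$, with coordinate $x$.

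Both $A$ and $A'$ are $\mathbb N$-graded with degree zero part $R$. Their augmentations give sections $o,o'\colon X\to Y$. By $\mathbb A^1$-invariance, these identify $N(A)$ and $N(A')$ with $N(X)$.

Let $\tilde Y$ be the schematic closure of $\mathbb P^1_{X[1/t]}$ in $Y\times_X\mathbb P^1_X$. Then $N(Y)\simeq N(\tilde Y)\simeq N(\mathbb P^1_X)$. The sections $(o,0)$ and $(o',\infty)$ factor through $\tilde Y$. Since $0$ and $\infty$ are $\mathbb A^1$-homotopic in $\mathbb P^1_X$, the sections $o$ and $o'$ induce the same map on $\pi_*N(Y)$.

If $a\in\pi_*N(X)$ dies on $X_n$, then Mayer–Vietoris gives $c\in\pi_*N(Y)$ with $o^*c=a$ and $o'^*c=0$. Hence $a=0$.

*Step 2: for $S=(R\otimes\Lambda)[u^{\pm1}]/(t-us)$, the map $\pi_*N(X)\to\pi_*N(S)$ is injective.* The ring $S$ is the filtered colimit of the rings $R[s^\Gamma][u^{\pm1}]/(t-us)$, where $\Gamma\subset\mathbb R_{\ge0}$ runs over the finitely generated submonoids containing $1$.

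Choose a $\mathbb Q$-basis of the span of $\Gamma$ that contains $1$, and replace its other elements by nearby rational numbers. This gives a monoid map $\Gamma\to\frac1n\mathbb N$ fixing $1$, for some $n$. So each of these rings has an $R$-algebra map to some $\mathcal O(X_n)$. Now apply Step 1.

*Step 3.* The ring $S$ is a localization of $S_0=(R_0\otimes\Lambda)[u]/(t-us)$. The sequence $s,\ t-us$ is regular, so $S_0$ is $s$-torsion-free. Let $K=\operatorname{Frac}(\kappa\otimes\Lambda)$, valued by the least exponent of $s$. Then
$$S_0/s\cong\mathcal O_K[y_1,\dots,y_r,u]/s.$$
By Theorem 5.1, $F(S)=0$. Since $V(t)=V(s)$ in $\operatorname{Spec}S$, sequence (6.1) gives
$$\pi_*N(S)=H\big((R/t)[u^{\pm1}]\big).$$
This is free over $H(R/t)$ on $1$ and $\{u\}$. Also $\{t\}=\{u\}+\{s\}=\{u\}$, because $s$ is an $\ell$-th power. So the composite
$$H(R/t)\cdot 1\oplus H(R/t)\cdot\{t\}\to\pi_*N(X)\to\pi_*N(S)$$
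is bijective. The second map is injective, so the first is bijective. ∎

**Lemma 6.2.** *Let $i\colon Z\to X$ and $M$ be as in §1. Suppose that, for every regular local ring whose residue characteristic occurs on $Z$, the purity map of $M$ at the closed point is an isomorphism on global sections in all weights. Then $M$ is pure along $i$.*

*Proof.* Purity maps are compatible with composition and with essentially smooth base change [DJK]. Since $i_*$ is conservative, it suffices to check the purity map on sections over $Y_Z$, in all weights, for $Y$ smooth over $X$. By the coniveau filtration, it suffices to check it on local cohomology at each point $z\in Y_Z$. This follows from two-out-of-three for the immersions
$$z\to\operatorname{Spec}\mathcal O_{Y_Z,z}\to\operatorname{Spec}\mathcal O_{Y,z}.\qquad∎$$

*Proof of Theorem A.* We first treat $H\mathbb Z/\ell$. Local rings of residue characteristic zero contain a field, so purity is known for them.

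Let $X$ be the spectrum of a regular local ring with closed point $x$, residue field $\kappa$ of characteristic $p$, and regular parameters $x_1,\dots,x_d$, where $d\ge1$. The purity map is multiplication by $e(x_1)\cdots e(x_d)$.

The scheme $X'$ of Lemma 2.1 is the blow-up of $x$, and $D=\mathbb P^{d-1}_\kappa$. Proposition 6.1 applies to its standard charts and to their intersections. By Mayer–Vietoris, multiplication by $e(\sigma)$ is an isomorphism $H(D)\cong H_D(X')$.

Lemma 2.1 then identifies $H_x(X)$ with the kernel of
$$h\colon H(D)\to H(D)/H(\kappa).$$
This kernel is free over $H(\kappa)$ on $h^{d-1}$, which corresponds to $e(x_1)\cdots e(x_d)$. By Lemma 6.2, $H\mathbb Z/\ell$ is absolutely pure.

The cone of any purity map for $H\mathbb Z$ therefore vanishes modulo every prime, so it equals its rationalization. Since $i^!$ preserves colimits, it is the cone of the purity map for $H\mathbb Q$. This is zero by [CD, Theorem 14.4.1]. ∎

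## 7. Consequences

*Proof of Theorem B.* By Lemma 6.2, it suffices to treat the closed point of a regular local ring $R$ of dimension $d$, with residue field $\kappa$ of characteristic $p>0$. Let $\delta\in\mathbf{SH}(\kappa)$ be the cone of the purity map for $\mathbf 1$. For a cellular spectrum $M$, the corresponding cone is $\delta\otimes M$.

Bachmann and Hopkins proved that $H\mathbb Z\simeq\mathrm{MGL}/(t_1,t_2,\dots)$ over every scheme [BH, Theorem 7.2]. So $H\mathbb Z$ is cellular, and Theorem A gives $\delta\otimes H\mathbb Z=0$.

We check that $\delta$ is bounded below for the homotopy $t$-structure. Over a base of dimension $d$, the Nisnevich sheaves $\underline\pi_{n+j,j}\mathbf 1$ vanish for $n<-d$ [Dru]. Every finitely generated separable extension $L/\kappa$ is the closed fibre of an essentially smooth local $R$-algebra of dimension $d$. Its spectrum and punctured spectrum have Nisnevich cohomological dimension at most $d$. Hence
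$$\pi_{n+j,j}\,\delta(L)=0\qquad\text{for }n<-2d-1.$$
Connectivity is detected on such fields [Hoy, §2], so $\delta$ is bounded below.

Suppose $\delta/\eta\neq0$, and let $\pi$ be its lowest nonzero homotopy module. We have $\underline\pi_0H\mathbb Z=(\underline\pi_0\mathbf 1)/\eta$, so the vanishing of $(\delta/\eta)\otimes H\mathbb Z$ gives $\pi/\eta=0$. But $\eta^2$ acts as zero on $\delta/\eta$. So $\pi=0$, a contradiction.

Thus $\delta/\eta=0$, and $\eta$ acts invertibly on $\delta$. It acts as zero on $\mathrm{MGL}$, so $\delta\otimes\mathrm{MGL}=0$. (The equivalence of purity for $H\mathbb Z$ and for $\mathrm{MGL}$ is also noted in [Jin].)

In $\mathrm{GW}(\mathbb F_p)$, the element $4$ is twice the hyperbolic form, which annihilates $\eta$. So $4$ annihilates $\delta$, and $\delta[1/2]=0$. If $p$ is odd, then $\delta=\delta[1/p]$, which is zero by [Jin, Theorem 1.4]. ∎

*Proof of Corollary C.* By Theorem A, the coniveau spectral sequence has the form
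$$E_1^{a,b}=\bigoplus_{x\in X^{(a)}}H^{b-a}(\kappa(x),\mathbb Z(j-a))\ \Longrightarrow\ H^{a+b}(X,\mathbb Z(j)).$$
Its terms vanish for $a>j$ and for $b>j$. So $H^{2j}(X,\mathbb Z(j))$ is the cokernel of
$$d_1\colon\bigoplus_{x\in X^{(j-1)}}\kappa(x)^\times\to\bigoplus_{x\in X^{(j)}}\mathbb Z.$$
Let $W\subset X$ be closed of codimension at least $j$. The same argument shows that $H^{2j}_W(X,\mathbb Z(j))$ is the free group of codimension $j$ cycles supported on $W$, and that $H_W^{2i}(X,\mathbb Z(i))=0$ for $i<j$.

The multiplicative Chern character $\mathrm{KGL}_{\mathbb Q}\simeq\bigoplus_iH\mathbb Q(i)[2i]$ [CD, §14] sends the Koszul complex of a function $f$ to $e(f)$. Localize at the codimension $j$ points of $W$ and use Koszul complexes of regular parameters. This shows that $\mathrm{ch}_j$ sends a perfect complex supported on $W$ to its codimension $j$ cycle.

Cycle groups are torsion-free. So the cup product of two properly intersecting prime cycles $[W]$ and $[W']$ is the cycle of $\mathcal O_W\otimes^L\mathcal O_{W'}$. This is Serre's formula.

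It remains to identify $d_1$. Let $W$ be the closure of $x\in X^{(j-1)}$, and localize at a point $y\in W\cap X^{(j)}$. Let $f\in\mathcal O_{X,y}$ be nonzero at $x$; such elements generate $\kappa(x)^\times$. The element $f(x)$ is represented by $\{f\}\cdot[W]$. Up to a universal sign, its boundary is $e(f)\cdot[W]$, which equals $\operatorname{div}_W(f)$ by Serre's formula. So the cokernel of $d_1$ is $\mathrm{CH}^j(X)$. ∎
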